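# Universal Tours for Planar and Doubling Metrics with Ratio $(\log n)^{2/3+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the universal traveling salesman problem, one linear order of a metric space is fixed in advance, and every requested subset is visited in that order. For planar graphs, graphs with an excluded minor, and doubling metrics, the best known competitive ratio is $O(\log n)$. Even on the square grid only a factor $\log\log n$ has been saved. It has been open whether the loss must be essentially logarithmic.

We show that it need not be. Every $n$-point metric from any of these classes has an order with ratio $(\log n)^{2/3+o(1)}$. The exponent does not depend on the dimension or on the excluded minor.

Christodoulou and Sgouritsa found a zig-zag obstruction in every ordering of a large hypercube. We construct orders in which a curve can zig-zag at few scales only, and we prove that no other source of loss is larger.

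## 1 Introduction

**Universal Tours.** A designer knows a metric space and chooses a linear order of its points. An adversary then requests a subset, which must be visited in the chosen order. The *competitive ratio* compares the length of this tour with the shortest tour of the subset, in the worst case.

Platzman and Bartholdi [PB89] obtained ratio $O(\log n)$ in the plane, and Bertsimas and Grigni [BG89] conjectured that no order does better. The bound $O(\log n)$ is now known for doubling metrics [JLN+05] and for graphs with an excluded minor [EM23, Liu25]. For the grid, Christodoulou and Sgouritsa [CS17] improved it to $O(\log n/\log\log n)$, while Hajiaghayi, Kleinberg and Leighton [HKL06] proved a lower bound of $\Omega((\log n/\log\log n)^{1/6})$. These results leave a basic question: *do planar or doubling metrics force a ratio of $(\log n)^{1-o(1)}$?*

**Zig-zag Paths.** In their work on cost-sharing protocols, Christodoulou and Sgouritsa [CS15] color each edge according to which endpoint comes first in the order. Applying Ramsey theory at one scale after another, they find in any ordered hypercube of large dimension a shortest path along which the order changes direction at every scale. Each such scale adds a constant to the ratio.

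Our orders limit similar changes of direction. We first prescribe the direction of short segments at each scale, so that reversals are rare along every curve. We then build an order that follows these directions.

**Example 1 (Rotating strips).** The following heuristic explains the exponent. Cut the plane into parallel strips, cut these by strips of half the width whose direction is turned by $1/W$, and continue for $L$ scales. Sort the points lexicographically by their strips.

A straight line suffers a reversal only when the strips turn through its direction, which happens about $L/W$ times. A curve can stay aligned with the strips for one more scale by bending through an angle $1/W$. This lengthens it by a factor $1+\Theta(W^{-2})$, so it can afford about $W^2$ bends. The total $L/W+W^2$ is smallest for $W\approx L^{1/3}$.

**Results.** Fix an excluded minor or a bound on the doubling dimension. For every $n$, every finite metric of the class has an order with ratio $(\log n)^{2/3+o(1)}$ on all sets of at most $n$ points (Theorem 15). This answers the question negatively. It covers weighted planar graphs and Euclidean spaces of every fixed dimension, with no dependence on the aspect ratio. The same bound follows for the Price of Anarchy of universal cost-sharing protocols on these networks (Corollary 16).

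We do not prove a matching lower bound.

**Open Question:** Does the same upper bound hold for all metrics of bounded Assouad–Nagata dimension?

**Techniques.** Our spaces have no global linear functions, so the strips of Example 1 are unavailable. We replace them by level sets of functions $f_k$ that change slowly with the scale $k$. Each $f_k$ combines distance functions taken from a few coarser scales, and coarser scales receive larger weights (Section 3).

An arc along which $f_k$ hardly changes is *flat*, and only flat arcs lack a prescribed direction. The main estimate says that flat arcs are rare on every curve, even one chosen after the order (Section 4). We then charge each step of the tour to a flat arc, to a bend of the optimal tour, or to a place where that tour passes close to itself (Section 5).

**Related Work.** For general metrics the ratio is $O(\log^2 n)$ [GHR06] and $\Omega(\log n)$ [GKSS10, BCK11]. For excluded minors, [HKL06] proved $O(\log^2 n)$. Kravaris [Kra24] showed that every order of the unit square loses $\Omega(\sqrt{\log n/\log\log n})$ on some $n$-point set.

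Hierarchical orders built from sparse covers go back to [JLN+05], and the first saving from a non-standard subdivision is due to [CS17]. Coordinates given by distances inside colored clusters are standard [LS05]. Our excess estimates are elementary relatives of Jones's traveling salesman theorem [Jon90] and of quantitative metric differentiation [AS14]. The passage from weak reachability to covers follows [GKS17].

## 2 Model and definitions

**Tours.** For a finite set $S$ in an ordered metric space, $\mathrm{cost}(S)$ is the sum of the distances between consecutive points of $S$. Its minimum over all orderings is $\mathrm{opt}(S)$. Closing the paths into cycles changes each quantity by a factor of at most 2.

**Metric Graphs and Covers.** A *metric graph* is a finite connected weighted graph in which the interior points of edges also belong to the space.

**Definition 2.** A *$(\delta,r)$-cover with $D$ colors* of a metric graph $X$ is a finite family of sets, called *clusters*, each with a center and a color in $\{1,\dots,D\}$, such that:

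1. clusters of the same color are disjoint;
2. each cluster lies within distance $7r$ of its center;
3. for every path $Y$ of length at most $r$ (possibly a single point), some cluster contains all points within $\delta r$ of $Y$ and has its center within $3\delta r$ of $Y$.

**Lemma 3.** Fix an excluded minor or a bound on the doubling dimension. For every $\delta\in(0,1)$ there is $D$ such that every finite metric of the class embeds, with distortion at most 2, in a metric graph that has $(\delta,r)$-covers with $D$ colors for all $r>0$.

*Proof.* Gupta and Talwar [GT08] embed a finite doubling metric, with distortion at most 2, in a metric graph whose doubling dimension is bounded in terms of the original one. In that graph, take the balls of radius $3r$ around a $\delta r$-net and color them greedily.

For excluded minors we use a theorem of Bourneuf and Pilipczuk [BP25]. Given an ordered partition of the vertices, a vertex *weakly $s$-reaches* a part $P$ if a path of length at most $s$ leads from it to $P$ and meets no part earlier than $P$. The theorem gives a function $c$ with the following property. For all $\rho,x>0$, every weighted $K_h$-minor-free graph has an ordered partition into connected parts of strong diameter at most $\rho$, in which each vertex weakly $x\rho$-reaches at most $c(h,x)$ parts.

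Subdivide the edges to length at most $\delta r$, and apply the theorem with $\rho=\delta r$ and $x=11/\delta$. Let $C_P$ be the union of the edges both of whose ends weakly $5r$-reach $P$. Its center is any vertex of $P$. Property 2 is immediate.

For property 3, take the edges that meet the $\delta r$-neighborhood of $Y$. They form a connected subgraph of diameter at most $5r$. The earliest part $P$ meeting this subgraph gives the required cluster.

Finally, suppose $C_P$ meets $C_{P'}$ and $P$ is earlier. Then the center of $P'$ weakly $11r$-reaches $P$. Hence greedy coloring uses at most $c(h,11/\delta)$ colors. ∎

**Parameters.** Fix $0<\varepsilon<1/10$ and an integer $b\ge57^{1/\varepsilon}$. Put $\delta=1/b$, and take $D$ and $(X,d)$ from Lemma 3. Let $W=b^m$ be the least power of $b$ that satisfies $W^3\ge\log_2 n$ and exceeds a large constant depending on $\varepsilon,b,D$. Set
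$$L=W^3,\qquad B=\lceil W^\varepsilon\rceil,\qquad \Delta=\lceil 9/\varepsilon\rceil,\qquad r_k=B^{-k}\quad(k\in\mathbb Z).$$
Thus $B^\Delta\ge L^3$. We call $k$ a *level*; larger levels are finer.

Constants in $O(\cdot)$ may depend on $\varepsilon,b,D$. We write $P\lesssim R$ if $P\le B^cR$ for an *absolute* constant $c$. This notation absorbs every factor $O(\log^{O(1)}W)$.

## 3 Construction of the Order

### 3.1 The functions $f_k$

Fix a $(\delta,r)$-cover for each $r$, and define $G_r:X\to\mathbb R^D$ as follows. If $x$ lies in a cluster $C$ of color $c$ and center $o$, the $c$-th coordinate of $G_r(x)$ is
$$\min\{d(x,o),\ 7\,d(x,X\setminus C)/\delta\}.$$
If $x$ lies in no cluster of color $c$, that coordinate is $0$. The map $G_r$ is $O(1)$-Lipschitz, and Definition 2 gives:

> **(G)** On every path of length at most $r$, some coordinate of $G_r$ equals $d(\cdot,o)$ for a point $o$ within $3\delta r$ of the path.

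Write $k=pW^2+sW+t$ with $0\le s,t<W$. We say that level $k$ belongs to *round* $s$ of *period* $p$. For $0\le i\le m$, an *$i$-block* is a set $Q$ of $b^i$ consecutive periods starting at a multiple $q$ of $b^i$. Put $r_Q=r_{qW^2}$ and $G_Q=G_{r_Q}$.

If $Q_i$ denotes the $i$-block containing $p$, define
$$\Phi_p=\big(b^{i-m}G_{Q_i}\big)_{i=0}^m:X\to\mathbb R^{(m+1)D}.$$
This map is $O(1)$-Lipschitz. Its $i$-th component changes once in $b^i$ periods. Hence, over any $O(W)$ consecutive periods,
$$\sum_p\mathrm{Lip}(\Phi_{p+1}-\Phi_p)=O(\log W).\tag{1}$$

**Lemma 4.** There are vectors $z_1,\dots,z_{W-1}\in\mathbb R^{(m+1)D}$ of norm at most $\log W$ with the following property. Put $y_s(v)=\max\{|\langle z_s,v\rangle|,|\langle z_{s+1},v\rangle|\}$. For every unit vector $v$, every $1\le T\le W$ and every interval $I\subseteq[1,W-2]$ of at most $T$ integers,
$$\sum_{s\in I}\min\{T,\ y_s(v)^{-2}\}\lesssim T.$$

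*Proof.* Take independent standard Gaussian vectors. The dimension is $O(\log W)$, so the norm bounds hold with high probability.

For fixed $v$ and $\theta$, the event $y_s(v)\le2\theta$ has probability at most $4\theta^2$. These events are independent for indices of equal parity. By Chernoff's bound, at most $48T\theta^2+2\log^3W$ of them occur in $I$, except with probability $2^{1-\log^3W}$.

Take a union bound over $I$, $T$, the powers of two $\theta\in[1/W,1]$, and a $W^{-2}$-net of the sphere. The net has $e^{O(\log^2W)}$ points. It follows that every unit $v$ has $\lesssim1+T\theta^2$ indices $s\in I$ with $y_s(v)\le\theta$. Summing over the powers of two $\theta\ge T^{-1/2}/2$ proves the lemma. ∎

Put $z_0=z_W=0$, and for $k=pW^2+sW+t$ define
$$\zeta_k=(W-t)z_s+tz_{s+1},\qquad f_k=\langle\zeta_k,\Phi_p\rangle .$$
Since $\zeta_k=0$ at the start of each period, for all $k$ we have
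$$\mathrm{Lip}(f_{k+1}-f_k)\le\log^2W,\qquad \mathrm{Lip}(f_k)\le W\log^2W.\tag{2}$$

### 3.2 Keys and cells

Let $d_{\min}$ be the least distance in $X$ between two points of the original metric. Choose a finite set $V\subset X$ that contains these points and meets every geodesic segment of length $d_{\min}/(2n)$. We order all of $V$.

At level $k$ we use the $(\delta,r_k)$-cover. Put $g_{k,c}(x)=\min\{r_k,d(x,X\setminus C)\}$ if $x$ lies in a cluster $C$ of color $c$, and $g_{k,c}(x)=0$ otherwise. These functions are 1-Lipschitz. Set
$$F_{k,0}=f_k,\qquad F_{k,c}=f_k+g_{k,c},\qquad h_k=\delta r_k/8.$$

The *label* of $x$ at level $k$ consists of the integers $\lfloor F_{k,c}(x)/h_k\rfloor$ for $c=0,\dots,D$, followed by a *name*. To define the name, take the first $c$ whose integer exceeds the $0$-th integer by at least 4. Such a $c$ exists, because some $g_{k,c}(x)$ is at least $8h_k$. The name is the cluster of color $c$ containing $x$. This cluster contains the ball of radius $3h_k$ around $x$. Therefore:

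> **(N)** Two points within distance $3h_k$ that have the same integers have the same name.

We next define *keys* $\kappa_k$, from fine levels to coarse ones. Choose one representative in each class of points of $V$ with equal $\kappa_{k+2\Delta}$. Let $x^k$ be the representative of the class of $x$, and let $\kappa_k(x)$ be the label of $x^k$ at level $k$. At very fine levels the labels separate $V$, and we start there with $x^k=x$.

Thus $\kappa_{k+2\Delta}$ determines $\kappa_k$. By induction, points with equal $\kappa_k$ are within $15r_k$ of each other, and
$$d(x,x^k)\le15r_{k+2\Delta}\le15r_k/L^6.\tag{3}$$

Fix $k_0$ with $r_{k_0+3\Delta}\ge n\,\mathrm{diam}X$. **The order $\prec$** compares the sequences $(\kappa_{k_0},\kappa_{k_0+1},\dots)$ lexicographically, with names ordered arbitrarily. A *$k$-cell* is a class of points whose keys agree at all levels up to $k$. Every cell is an interval of the order.

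**Lemma 5.** Let $U\subseteq V$ have diameter at most $r_{k+1}$, and let $\omega$ be the oscillation of $f_k$ on $U$. Then the number of $k$-cells meeting $U$ is $\lesssim1+\omega/r_k\lesssim W$.

*Proof.* Split $U$ into at most $1+\omega/r_{k+1}$ sets on which $f_k$ varies by at most $r_{k+1}$. Consider one such set and a level $j\in(k-2\Delta,k]$. By (2) and (3), each $F_{j,c}(x^j)$ varies on the set by at most $h_j$. So each integer takes at most two values, and by (N) the integers determine the name. These $2\Delta$ keys determine all coarser ones, so the set meets $O(1)$ cells. ∎

**Lemma 6.** Let $r_{k+1}<\rho\le r_k$, and let $x,y$ lie in the same $(k-\Delta)$-cell. If $d(x,y)\le20\rho$ and $f_k(y)-f_k(x)\ge B\rho/2$, then $x\prec y$.

*Proof.* For $k-\Delta<j\le k+1$ and all $c$, (2) and (3) give
$$F_{j,c}(y^j)-F_{j,c}(x^j)\ge21\rho\ge d(x^j,y^j).$$
Since $21\rho>h_{k+1}$, the keys first differ at one of these levels $j$. There every integer of $y$ is at least the corresponding integer of $x$. If all were equal, then $h_j>21\rho$, and (N) would make the names equal too. So the first difference is an integer that is larger for $y$. ∎

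## 4 Few Arcs are Flat

Fix a path $\gamma:[0,\ell]\to X$ parametrized by length. An *arc* is the restriction of $\gamma$ to a subinterval. Arcs are *disjoint* if their parameter intervals have disjoint interiors. For an arc $A$, let $|A|$ be its length, let $d(A)$ be its *chord* (the distance between its ends), and let $f[A]$ be the increment of a function $f$ between its ends.

The *$\rho$-pieces* of an arc are obtained by cutting it each time the distance from the previous cut reaches $\rho$. They have diameter at most $2\rho$. All but possibly the last are *full*, meaning that they have chord $\rho$.

**Definition 7.** An arc $A$ has *level* $k$ if $r_{k+1}<\mathrm{diam}A\le r_k$. It is then *flat* if $|f_k[A]|\le2Br_k$. Let $N_k$ be the largest number of disjoint flat arcs of level $k$.

The main result of this section is that $\sum N_kr_k\lesssim W^2\ell$ over any $L$ consecutive levels. The trivial bound is about $W^3\ell$.

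**Proof Overview.** In period $p$, define the *velocity* of an arc as $v(A)=\Phi_p[A]/d(A)$, or as $0$ if $d(A)=0$. Flatness says roughly that $\langle\zeta_k,v(A)\rangle$ is small. Lemma 4 prevents this from happening often for a fixed velocity of substantial norm. It remains to show that velocities change little (Section 4.1) and that they are rarely short (Section 4.2). Section 4.3 combines the three facts.

### 4.1 Excess

The *excess* $\mathrm{ex}(A)$ *at resolution $r$* is the supremum of (length of $P$) $-\,d(A)$ over all polygons $P$ inscribed in $A$ that have the same ends and at most $100|A|/r$ vertices. It is $0$ if there is no such polygon. For $\rho\ge r$, any disjoint full $\rho$-pieces lying in $A$ satisfy
$$\rho\cdot(\text{their number})\le d(A)+\mathrm{ex}(A).\tag{4}$$

For $0<a\le B/2$ and a period $p$, define $\mathrm{ex}_a(A)$ in the same way, but measure the polygon and the chord in the metric
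$$d_{a,p}(x,y)=\big(a^2d(x,y)^2+|\Phi_p(x)-\Phi_p(y)|^2\big)^{1/2}\le B\,d(x,y).$$

A *batch with range $[r,R]$* is a family of disjoint arcs of diameter at most $R$. Its excesses are taken at resolution $r$, and in the period of some level $k$ with $r\le r_k\le R$.

**Lemma 8.** Consider at most $L^2$ batches, attached to $O(W)$ consecutive periods. Suppose every positive number lies in $\lesssim1$ of their intervals $[r/L^3,R]$. Then the sum of $\mathrm{ex}$ over all their arcs is $\lesssim\ell$. For fixed $a$, so is the sum of $\mathrm{ex}_a$.

*Proof.* Let $V_p(t)$ be the infimum of the $d_{a,p}$-lengths of polygons inscribed in $\gamma$ that cut it into arcs of $d$-diameter at most $t$. It is nonincreasing in $t$ and lies in $[0,B\ell]$.

Fix a batch and a polygon in each of its arcs. Insert their at most $100\ell/r$ vertices into a nearly optimal polygon for $V_p(r/L^3)$. Each insertion costs at most $2Br/L^3$. Then replace the part inside each arc of the batch by its chord. This gives
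$$\sum\mathrm{ex}_a(A)\le V_p(r/L^3)-V_p(R)+200B\ell/L^3.$$

Split the batches into $\lesssim1$ sequences with disjoint intervals. Along each sequence the bounds telescope, up to the changes of period. These cost $O(\ell\log W)$ in total, by (1) and the inequality $|V_{p+1}(t)-V_p(t)|\le\ell\,\mathrm{Lip}(\Phi_{p+1}-\Phi_p)$. For $\mathrm{ex}$, use $d$ in place of $d_{a,p}$. ∎

**Lemma 9.** Let $A_i$ be disjoint subarcs of $A$ whose ends, together with those of $A$, form a polygon allowed in the definition of excess. If $A$ and all $A_i$ have velocity of norm at most $a$, then
$$\sum d(A_i)\le d(A)+\frac{2\,\mathrm{ex}_a(A)}a,\qquad \sum d(A_i)\,|v(A_i)-v(A)|^2\le6a\,\mathrm{ex}_a(A).$$

*Proof.* Associate with each edge $E$ of the polygon the vector $\vec E=(a\,d(E),\Phi_p[E])$. Let $e$ be the unit vector in direction $(a,v(A))$. Its first coordinate $e_1$ is at least $1/\sqrt2$. Then
$$\mathrm{ex}_a(A)\ge\sum_E\big(|\vec E|-\langle e,\vec E\rangle\big)+e_1a\Big(\sum_Ed(E)-d(A)\Big).$$
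All terms are nonnegative, which gives the first bound.

The vector $(a,v(A_i))$ has norm at most $\sqrt2a$, and its distance from the line $\mathbb Re$ is at least $|v(A_i)-v(A)|/\sqrt2$. So the term of $A_i$ is at least $d(A_i)|v(A_i)-v(A)|^2/(4\sqrt2a)$. ∎

### 4.2 Short velocities

Fix $L$ consecutive levels. Choose $N_k$ disjoint flat arcs at each level $k$, and give each of them weight $r_k$. We discard three kinds of arcs.

- Arcs whose interior contains an end of a chosen arc of a coarser level. An arc of level $k$ causes a loss of at most $2r_k/(B-1)$, so at least half of the weight survives.
- Arcs whose level is in the first or last round of a period. There are $O(W^2)$ such levels, so their weight is $\lesssim W^2\ell$.
- Arcs with chord less than half their diameter. Their excess at resolution $r_{k+1}$ is at least half their diameter. By Lemma 8 their weight is $\lesssim\ell$.

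Let $\mathcal A$ be the remaining family. Any two of its arcs are nested or disjoint, and each has weight at most $2B$ times its chord.

Call $A\in\mathcal A$ *$i$-dark* if $|G_Q[A]|\le d(A)/2$ for every $i'\ge i$, where $Q$ is the $i'$-block containing its period. For an $i$-block $Q$, let $Z(Q)$ be the largest total chord of disjoint $i$-dark arcs with periods in $Q$. Let $Z_i$ be the sum of $Z(Q)$ over all $i$-blocks.

**Lemma 10.** $Z_i\lesssim\ell$ for all $0\le i\le m$.

*Proof.* Our levels meet at most two $m$-blocks, so $Z_m\le2\ell$.

Fix an $(i+1)$-block $Q'$. For each of the $b$ $i$-blocks $Q\subset Q'$, let $\mathcal B_Q$ attain $Z(Q)$. Let $\mathcal M$ consist of the maximal arcs of $\bigcup\mathcal B_Q$. These are disjoint and $(i+1)$-dark, so their total chord is at most $Z(Q')$. Every other arc of $\mathcal B_Q$ lies in some $A\in\mathcal M$ from an earlier block.

Take excesses at the finest scale of $Q'$. We claim that for such $Q$ and $A$,
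$$\sum_{A'\in\mathcal B_Q,\ A'\subset A}d(A')\le56\,\delta\,d(A)+3\,\mathrm{ex}(A).\tag{5}$$

Because we discarded the outer rounds, $d(A)\ge r_Q$, and each $A'$ has diameter at most $r_Q/B$. Cut $A$ into its $(r_Q/2)$-pieces. By (4), their number $N$ satisfies $Nr_Q/2\le2d(A)+\mathrm{ex}(A)$. Set aside the at most $N$ arcs $A'$ with a cut in their interior.

In each piece $e$, form the polygon through its ends and the ends of the remaining arcs $A'\subseteq e$. Let $\lambda_e$ be its length, and let $\tau_e$ be the total chord of these arcs. Then $\sum_e(\lambda_e-d(e))\le\mathrm{ex}(A)$.

If $\lambda_e>r_Q$, then $\tau_e\le\lambda_e\le2(\lambda_e-d(e))$.

Otherwise, join consecutive vertices by geodesics and apply (G) to the resulting path. We obtain a coordinate $g=d(\cdot,o)$ of $G_Q$ that is at most $3\delta r_Q$ at some point of the path. Add that point as a vertex. The absolute increments of $g$ along the polygon now sum to at least $d(e)-6\delta r_Q$. Each edge contributes at most its length. Each edge coming from an arc $A'$ contributes at most half its length, except possibly the one that we split. Hence
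$$\tau_e\le2(\lambda_e-d(e))+12\delta r_Q+r_Q/B.$$

In total, the left side of (5) is at most $2\,\mathrm{ex}(A)+14\delta Nr_Q$. This proves (5).

Sum (5) over $A$ and over the $b=1/\delta$ blocks $Q$:
$$\sum_{Q\subset Q'}Z(Q)\le57\,Z(Q')+3b\sum_{A\in\mathcal M}\mathrm{ex}(A).$$
Lemma 8, with one batch for each $Q'$, gives $Z_i\le57Z_{i+1}+B^c\ell$ for an absolute constant $c$. Finally, $57^m\le B$ by the choice of $b$. ∎

### 4.3 Counting flat arcs

**Theorem 11.** Over any $L$ consecutive levels, $\sum_kN_kr_k\lesssim W^2\ell$.

*Proof.* It suffices to bound the total chord of $\mathcal A$. An arc with $|v(A)|\le b^{i-m}/2$ is $i$-dark. A period has $W^2$ levels, so the arcs with $|v(A)|\le1/(2W)$ contribute at most $W^2Z_0\lesssim W^2\ell$.

The other arcs fall into $O(\log W)$ classes of the form $a/2<|v(A)|\le a$, where $1/W\le a=O(1)$. Fix one class and consider only its arcs. Put
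$$\chi_s(v)=\min\{W,\ a/y_s(v)^2\}.$$

*Step 1: one round.* Let $A$ be maximal among the arcs of round $s$ of some period. Take its excess at the scale that immediately follows the round. We show that the arcs of this round inside $A$ have total chord
$$\lesssim\chi_s(v(A))\,d(A)+W^2\,\mathrm{ex}_a(A).\tag{6}$$

By Lemma 9, each single level contributes at most $d(A)+2W\mathrm{ex}_a(A)$. Write $y=y_s(v(A))$. If $y=0$, then (6) follows at once, so assume $y>0$.

During the round, $\sigma_k=\langle\zeta_k,v(A)\rangle$ is an arithmetic progression. For $u\ge y$, at most $5u/y$ of its terms satisfy $|\sigma_k|\le u$. This is trivial if $u\ge Wy/2$. Otherwise, a single such term forces the common difference to have absolute value at least $y/2$.

Choose $u=B^3a/y$. Since $y\le a\log W$, we have $u\ge\max\{y,8B^2\}$. There are $\lesssim\chi_s(v(A))$ levels with $|\sigma_k|\le u$, and their contribution satisfies (6).

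At any other level $k$, each arc $A'$ has $|\langle\zeta_k,v(A')\rangle|\le4B^2$ by flatness. Therefore
$$|v(A')-v(A)|\ge\frac{|\sigma_k|}{2W\log W}.$$
By Lemma 9, this level contributes $\lesssim W^2a\,\mathrm{ex}_a(A)/\sigma_k^2$. Dyadic summation gives $\sum_{|\sigma_k|>u}\sigma_k^{-2}\le20/(uy)\le1/a$. This proves (6).

*Step 2: one session.* Let $T=\min\{\lceil aW\rceil,W\}$. Divide the inner rounds of each period into $\lesssim1/a$ *sessions* of at most $T$ consecutive rounds. Let $A$ be maximal among the arcs of a session, and put $v=v(A)$. Take its excess at the scale that immediately follows the session.

For a round $s$ of the session, let $A'$ range over the maximal arcs of that round inside $A$. We claim that
$$\sum_{A'}\chi_s(v(A'))\,d(A')\lesssim\chi_s(v)\big(d(A)+W\mathrm{ex}_a(A)\big).\tag{7}$$

The first part of Lemma 9 handles the arcs with $\chi_s(v(A'))\le4\chi_s(v)$. If there are other arcs, then $\chi_s(v)=a/y_s(v)^2$, and each of them has $y_s(v(A'))<y_s(v)/2$. They therefore satisfy $|v(A')-v|\ge y_s(v)/(2\log W)$. By the second part of Lemma 9, their total chord is $\lesssim\chi_s(v)\,\mathrm{ex}_a(A)$. Since $\chi_s\le W$, (7) follows.

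By Lemma 4, the sum of $\chi_s(v)$ over the session is $\lesssim T/a\lesssim W$.

*Step 3: all sessions.* Apply Lemma 8 twice, with one batch per round and with one batch per session. Together with (6) and (7), this bounds the total chord of the class by
$$\lesssim W^2\ell+W\sum_{\text{sessions}}\ \sum_{A\text{ maximal}}d(A).$$
It remains to show that the double sum is $\lesssim W\ell$.

If $a>1/2$, there are $\lesssim W$ sessions, and each contributes at most $\ell$. Otherwise let $i$ be the least index with $b^{i-m}\ge2a$. All arcs of the class are $i$-dark. Since $b^i\le2abW$, an $i$-block contains $\lesssim W$ sessions. The double sum is thus $\lesssim WZ_i$, and Lemma 10 completes the proof. ∎

## 5 Upper Bound on the Tour

Let $S$ be a request of between 2 and $n$ points. Let $\gamma$ be an optimal path through it in $X$, made of geodesics, and let $\ell$ be its length. We show that $\mathrm{cost}(S)\lesssim W^2\ell$.

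Adding points cannot decrease the cost. So we add at most $2n$ points of $V$ on $\gamma$, after which every arc of length $\ell/n$ meets $S$.

A *jump* goes from $x\in S$ to its successor $x^+$ in $S$. Jumps of length at most $64\ell/n$ contribute $O(\ell)$. Every other jump has length in $(8\rho,16\rho]$ for a power of two $\rho\in(4\ell/n,\ell/8)$, which we call its *scale*. There are at most $L$ scales, and every arc of length $\rho/4$ meets $S$. For a scale $\rho$, define $k$ by $r_{k+1}<\rho\le r_k$, and put $\rho'=r_{k+3}/2$. All levels used below lie among $L$ consecutive ones.

A $(k+2)$-cell is an interval of diameter less than $\rho$, so at most one jump of scale $\rho$ starts in it. Lemma 5 and (2) now give:

> **(J)** If a set has diameter at most $2\rho'$ and $f_k$ has oscillation $\omega$ on it, then $\lesssim1+\omega/\rho\lesssim W$ jumps of scale $\rho$ start in it.

### 5.1 Steep pieces

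For a $\rho$-piece $e$ of $\gamma$, let $e^*$ be the arc formed by $e$ and the 20 pieces on each side. Take excesses at resolution $\rho'$ and in the period of $k$. At each scale the arcs $e^*$ split into 41 batches with range $[\rho',43r_k]$. So Lemma 8 applies to them, and likewise to the pieces themselves.

Call $e$ *straight* if $e^*$ consists of 41 full pieces and $\mathrm{ex}(e^*)\le\rho$. In that case $d(e^*)\ge40\rho$. If $u$ is the first point of $e^*$, the excess bound also gives
$$|d(u,y)-d(u,x)|\ge d(x,y)-\rho\qquad(x,y\in e^*).\tag{8}$$

For a straight piece put
$$\alpha=\frac{f_k[e^*]}{d(e^*)},\qquad \beta=\frac1\rho\max_{x\in e^*}\big|f_k(x)-f_k(u)-\alpha\,d(u,x)\big|.$$
Call it *steep* if $|\alpha|>B$ and $\beta\le|\alpha|/10$. Call a jump of scale $\rho$ *remote* if its ends lie in different $(k-\Delta)$-cells.

**Lemma 12.** The jumps that are remote, or that start in a non-steep piece of their scale, have total length $\lesssim W^2\ell$.

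*Proof.* *Remote jumps.* By Lemma 5, $S$ meets $\lesssim W(1+\ell/r_j)$ $j$-cells. Consider the first level $j$ at which the ends of a remote jump differ. The levels with $r_j\ge\ell$ account for $\lesssim W$ jumps altogether, each of length at most $\ell$. Any other level accounts for $\lesssim W\ell/r_j$ remote jumps, each of length at most $16r_j/L^3$. The total is $\lesssim W\ell$.

*Pieces that are not straight.* Cut $e$ into $\rho'$-pieces. By (4) and (J), the jumps starting in $e$ have total length $\lesssim W(\rho+\mathrm{ex}(e))$. Except for $O(1)$ pieces per scale near the ends of $\gamma$, we have $\rho<\mathrm{ex}(e^*)$. Lemma 8 bounds the total by $\lesssim W\ell$.

*Straight pieces that are not steep.* By (4), such a piece has $\lesssim1$ $\rho'$-pieces. By (J), the number of its jumps is $\lesssim1+|\alpha|+\beta$. This is $\lesssim\beta^2$ if $|\alpha|>B$, and $\lesssim1+\beta^2$ otherwise.

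If $|\alpha|\le B$, then $e^*$ has level $k-1$ or $k$ and is flat by (2). So by Theorem 11 the terms $1$ contribute $\lesssim W^2\ell$.

For the terms $\beta^2$, let $A$ be the subarc of $e^*$ from $u$ to $x$. Then
$$f_k(x)-f_k(u)-\alpha\,d(u,x)=d(A)\,\langle\zeta_k,v(A)-v(e^*)\rangle .$$
Lemma 9 with $a=B/2$ gives $\beta^2\rho\lesssim W^2\mathrm{ex}_a(e^*)$. Now apply Lemma 8. ∎

### 5.2 Jumps from steep pieces

Consider a jump that is not remote and starts at a point $x$ of a steep piece $e$. Call it *lateral* if $|f_k(x^+)-f_k(x)|\le3|\alpha|\rho$, and *forward* otherwise.

**Lemma 13.** The lateral jumps have total length $\lesssim W^2\ell$.

*Proof.* For $E\subseteq X$, let $H_t(E)$ be the infimum of $\sum\mathrm{diam}\,U_i$ over covers of $E$ by sets $U_i$ of diameter at most $t$. This quantity is nonincreasing in $t$, is at least $\mathrm{diam}E$ for connected $E$, and is additive over sets at distance more than $t$.

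Let $\Gamma$ be the image of $\gamma$, so that $H_t(\Gamma)\le\ell$. Put
$$t=\rho/W^2,\qquad \eta_\rho=H_t(\Gamma)-H_{300\rho}(\Gamma).$$
Telescoping gives $\sum_\rho\eta_\rho\lesssim\ell$.

Suppose sets $E_i\subseteq\Gamma$ have diameter at most $250\rho$ and mutual distances more than $t$. In a nearly optimal cover of $\Gamma$, merge all the sets that meet $E_i$, for each $i$. This shows that
$$\sum_i\big(H_t(E_i)-\mathrm{diam}E_i-2t\big)\le\eta_\rho.\tag{9}$$

Now take a lateral jump from $x\in e$. If $y\in e^*$ is within $\rho$ of $x^+$, then $d(x,y)\ge7\rho$. By (8) and steepness, $|f_k(y)-f_k(x)|\ge5|\alpha|\rho$. Hence $|f_k(y)-f_k(x^+)|\ge2B\rho$. By (2), it follows that $x^+$ is at distance at least $2\rho/W$ from $e^*$.

Let $E$ be the union of $e^*$ and an arc of diameter $\rho/W$ through $x^+$. All of $e^*$ lies within $22\rho$ of $x$, so the added points are within $39\rho$ of every point of $e^*$. Thus $\mathrm{diam}E=\mathrm{diam}\,e^*$, and $H_t(E)\ge\mathrm{diam}E+\rho/W$.

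Choose a maximal $100\rho$-separated set of starting points of lateral jumps of scale $\rho$, and let $M$ be its size. Applying (9) to the corresponding sets $E$ gives $M\rho\le2W\eta_\rho$.

Choose also a maximal $\rho'$-separated set of these starting points, and let $M'$ be its size. Take an arc of diameter $\rho'/3$ through each of its points. Group these arcs according to the nearest of the previous $M$ points. Applying (9) to the groups gives $M'\rho'/3\le202M\rho+\eta_\rho$.

Hence $M'\rho\lesssim W\eta_\rho$. By (J), the lateral jumps of scale $\rho$ have total length $\lesssim WM'\rho\lesssim W^2\eta_\rho$. Sum over $\rho$. ∎

**Lemma 14.** The forward jumps have total length $\lesssim W^2\ell$.

*Proof.* By Lemma 6, a forward jump satisfies $f_k(x^+)-f_k(x)>3|\alpha|\rho$.

*Each piece emits few of them.* Suppose two forward jumps start at $x\prec x'$ in $e$ and in the same $(k-\Delta)$-cell. The oscillation of $f_k$ on $e$ is at most $2.2|\alpha|\rho$. So $f_k(x^+)-f_k(x')\ge B\rho/2$, and Lemma 6 gives $x'\prec x^+$, which is impossible. By Lemma 5, $e$ meets $\lesssim1$ such cells. It therefore emits $\lesssim1$ forward jumps.

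*They start near a cut.* Since every arc of length $\rho/4$ meets $S$, there is $y\in S$ on $e^*$ with
$$\mathrm{sign}(\alpha)\,\big(d(u,y)-d(u,x)\big)\in[5\rho/4,\ 7\rho/4].$$
Then $d(x,y)\le3\rho$ by (8), and $|\alpha|\rho\le f_k(y)-f_k(x)\le2|\alpha|\rho$. If $y$ were in the $(k-\Delta)$-cell of $x$, Lemma 6 would give $x\prec y\prec x^+$.

So the keys of $x$ and $y$ differ at a level $j\le k-\Delta$. Since $\kappa_{j+2\Delta}$ determines $\kappa_j$, we may take $j>k-3\Delta$. By (N), one of the integers differs. By (2) and (3), there is then a $c$ such that $F_{j,c}(x)$ is within $\mu_j=r_j/L^2$ of a multiple of $h_j$. Call any point with this property *$(j,c)$-marginal*.

*Marginal points are rare.* Fix $j$ and $c$. They concern $O(\log W)$ scales, all in $[r_{j+3\Delta},\mu_j]$. Only $O(1)$ relevant levels have $\mu_j>\ell$, and these contribute $\lesssim\ell$.

For the other levels, let $M_j$ be the number of $\mu_j$-pieces of $\gamma$ containing a $(j,c)$-marginal point. By (4), at resolution $r_{j+3\Delta}$, such a piece $A$ meets at most $(3\mu_j+\mathrm{ex}(A))/\rho$ $\rho$-pieces. Lemma 8 bounds the sum of the excesses. It therefore suffices to show that $\sum_jM_j\mu_j\lesssim W^2\ell$.

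Pick a marginal point in every second one of these $M_j$ pieces. Consecutive picks bound disjoint arcs of diameter at least $\mu_j$. At most $L\ell/r_j$ of these arcs have diameter above $r_j/L$.

On any other such arc $A$, the function $F_{j,c}$ varies by at most $h_j/2$. Both ends of $A$ are then near the same multiple of $h_j$, so $|F_{j,c}[A]|\le2\mu_j$. The level of $A$ lies in $[j,j+\Delta]$, and (2) shows that $A$ is flat. Consequently
$$M_j\mu_j\le2\mu_j+2\ell/L+2\sum_{i=j}^{j+\Delta}N_ir_i.$$
Sum over $j$ and apply Theorem 11. ∎

### 5.3 The main theorem

**Theorem 15.** Fix an excluded minor or a bound on the doubling dimension. For every $\varepsilon'>0$ there is a constant $C$ with the following property. For every $n\ge2$, every finite metric of the class has a linear order such that
$$\mathrm{cost}(S)\le C(\log n)^{2/3+\varepsilon'}\,\mathrm{opt}(S)\qquad\text{whenever }|S|\le n.$$

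*Proof.* Lemmas 12, 13 and 14 cover all jumps longer than $64\ell/n$. Hence $\mathrm{cost}(S)\le B^cW^2\ell$ for an absolute constant $c$. The embedding of Lemma 3 loses a further factor of at most 2. Since $B\le2W^\varepsilon$ and $W=O((\log n)^{1/3})$, the ratio is $O((\log n)^{(2+c\varepsilon)/3})$. Choose $\varepsilon$ small enough. ∎

**Corollary 16.** In the multicast game of [CS15], every $n$-vertex network with a fixed excluded minor or with bounded doubling dimension has a universal ordered protocol with Price of Anarchy at most $(\log n)^{2/3+o(1)}$.

*Proof.* Use the order of Theorem 15. As observed in [CS15], at equilibrium each active player pays at most her distance to the preceding active player, and the first pays at most her distance to the root. That last distance is at most the cost of the minimum Steiner tree, and $\mathrm{opt}(S)$ is at most twice that cost. ∎

## References

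[AS14] J. Azzam and R. Schul. A quantitative metric differentiation theorem. *Proc. Amer. Math. Soc.*, 2014.

[BCK11] A. Bhalgat, D. Chakrabarty and S. Khanna. Optimal lower bounds for universal and differentially private Steiner trees and TSPs. *APPROX*, 2011.

[BG89] D. Bertsimas and M. Grigni. Worst-case examples for the spacefilling curve heuristic for the Euclidean traveling salesman problem. *Oper. Res. Lett.*, 1989.

[BP25] R. Bourneuf and M. Pilipczuk. Bounding $\varepsilon$-scatter dimension via metric sparsity. *SODA*, 2025.

[CS15] G. Christodoulou and A. Sgouritsa. Designing networks with good equilibria under uncertainty. arXiv:1503.03392, 2015.

[CS17] G. Christodoulou and A. Sgouritsa. An improved upper bound for the universal TSP on the grid. *SODA*, 2017.

[EM23] A. Erschler and I. Mitrofanov. Assouad–Nagata dimension and gap for ordered metric spaces. *Comment. Math. Helv.*, 2023.

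[GHR06] A. Gupta, M. Hajiaghayi and H. Räcke. Oblivious network design. *SODA*, 2006.

[GKS17] M. Grohe, S. Kreutzer and S. Siebertz. Deciding first-order properties of nowhere dense graphs. *J. ACM*, 2017.

[GKSS10] I. Gorodezky, R. Kleinberg, D. Shmoys and G. Spencer. Improved lower bounds for the universal and a priori TSP. *APPROX*, 2010.

[GT08] A. Gupta and K. Talwar. How to complete a doubling metric. *LATIN*, 2008.

[HKL06] M. Hajiaghayi, R. Kleinberg and T. Leighton. Improved lower and upper bounds for universal TSP in planar metrics. *SODA*, 2006.

[JLN+05] L. Jia, G. Lin, G. Noubir, R. Rajaraman and R. Sundaram. Universal approximations for TSP, Steiner tree, and set cover. *STOC*, 2005.

[Jon90] P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.*, 1990.

[Kra24] C. Kravaris. Lower bounds for the universal TSP on the plane. arXiv:2412.16448, 2024.

[Liu25] C.-H. Liu. Assouad–Nagata dimension of minor-closed metrics. *Proc. London Math. Soc.*, 2025.

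[LS05] U. Lang and T. Schlichenmaier. Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions. *Int. Math. Res. Not.*, 2005.

[PB89] L. Platzman and J. Bartholdi. Spacefilling curves and the planar travelling salesman problem. *J. ACM*, 1989.
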